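\documentclass[10pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem*{thmbound}{Theorem~\ref{thm:bound}}
\newtheorem*{thmquantum}{Theorem~\ref{thm:main}(iii)}
\theoremstyle{definition}
\newtheorem{example}[subsection]{Example}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\TT}{\mathbf T}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fM}{\mathfrak M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cW}{\mathcal W}
\newcommand{\tW}{\widetilde{\mathcal W}}
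\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\ula}{\underline\lambda}
\newcommand{\bb}{{\boldsymbol\beta}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Wh}{Wh}

\begin{document}
\title{The quantum Hikita conjecture for affine Grassmannian slices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A slice $\cW$ in the affine Grassmannian of a simply laced group is symplectic dual to a Nakajima quiver variety $\fM_0$. The Hikita conjecture makes two predictions for this pair, and the one about the cohomology of the resolved quiver variety is known. We prove the other one for all resolutions $\tW\to\cW$ by convolution of minuscule orbits: the ring $H^*(\tW)$ is the coordinate ring of the torus fixed subscheme of $\fM_0$. We also prove Nakajima's equivariant refinement and the quantum Hikita conjecture of Kamnitzer, McBreen and Proudfoot in this direction. The proof is uniform in types $A$, $D$, $E_6$ and $E_7$.
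\end{abstract}
\maketitle

\section{Introduction}
Let $X$ and $X^!$ be symplectic dual, and let $\widetilde X\to X$ be a symplectic resolution. Hikita \cite{Hik17} conjectured that $H^*(\widetilde X)$ is the coordinate ring of the subscheme of $X^!$ fixed by a maximal Hamiltonian torus. There are two successive refinements. Nakajima's (see \cite[\S8]{KTWWY19}) compares the equivariant cohomology of $\widetilde X$ with the $B$-algebra of the quantization of $X^!$. The quantum Hikita conjecture \cite{KMP21} compares a specialization of the quantum $D$-module of $\widetilde X$ with the $D$-module of graded traces of that quantization. These statements are not formal consequences of duality, and the first of them can fail \cite{HKM24}.

A quiver gauge theory gives a dual pair to which the conjectures apply in two ways. When $\widetilde X$ is the Nakajima quiver variety, much is known. Dynkin quivers are treated in \cite{KTWWY19,DK25}, the Jordan quiver in \cite{KS22}, and arbitrary quivers in the recent preprint \cite{OAI26}; see also \cite{VV26}. The quantum conjecture in this direction is studied through quasimaps in \cite{DKK26}. In the classical conjecture, both rings are then quotients of the cohomology of the classifying space of the gauge group.

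This paper concerns the opposite direction, in which $\widetilde X$ is the resolved Coulomb branch and the fixed points are taken in the quiver variety. This is the direction needed by Setiabrata \cite{Set24}, who proposes to obtain new cases of the conjecture by reducing $X$ by a torus and starts from an equivariant Hikita isomorphism for a quiver variety $X^!$. In type $A$ the two directions are equivalent, because the Coulomb branches are again quiver varieties \cite{MV22}. In types $D$ and $E$ there is no such symmetry, and to our knowledge only special cases such as $T^*(G/P)$ have been treated.\\

Let $G$ be an adjoint simple group of type $ADE$, with Lie algebra $\g$, maximal torus $T$, Cartan subalgebra $\h$ and Weyl group $W$. We identify weights and coweights by the form with $(\alpha,\alpha)=2$. Fix minuscule fundamental weights $\lambda_a=\omega_{i_a}$ for $1\le a\le k$, with sum $\lambda$, and a dominant weight $\mu=\lambda-\sum v_j\alpha_j$ with $v_j\in\ZZ_{\ge0}$. Let $\cW$ be the transversal slice to $\Gr^\mu$ in $\overline{\Gr}{}^\lambda$, and let $\tW$ be its preimage in the convolution of $\Gr^{\lambda_1},\dots,\Gr^{\lambda_k}$. This is a symplectic resolution \cite{KWWY14}, with an action of the product $\TT$ of $T$ and loop rotation. Put $S=\CC[\h]$, so that $H^*_\TT(\mathrm{pt})=S[\hbar]$, and write $\zeta$ for a variable point of $\h$.

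The slice $\cW$ is a Coulomb branch \cite{BFN19}. The corresponding Higgs branch is the affine quiver variety $\fM_0$ with dimension vector $(v_j)$ and one framing line at $i_a$ for each $a$. The torus $F=(\CC^\times)^k$ scales these lines. Let $\cA_\hbar=\bigoplus_{\kappa\in\ZZ^k}\cA_\hbar^\kappa$ be the quantization of $\fM_0$ over $S[\hbar]$, decomposed into weight spaces for the quantum moment map $(h_1,\dots,h_k)$ of $F$. Let $\Sigma\subset\ZZ^k$ be the monoid generated by the $\varepsilon_a-\varepsilon_b$ with $a<b$, and let $\cO=\CC[q_a/q_b,\,(1-q_a/q_b)^{-1}\colon a<b]$. The $B$-algebra and the $D$-module of graded traces are
\[
\cB_\hbar=\frac{\cA_\hbar^0}{\sum_{\kappa\in\Sigma\setminus0}\cA_\hbar^\kappa\cA_\hbar^{-\kappa}},\qquad
M=\frac{\cO\otimes\cA_\hbar^0}{\cO\cdot\{xy-q^\kappa yx\colon \kappa\in\Sigma,\ x\in\cA_\hbar^\kappa,\ y\in\cA_\hbar^{-\kappa}\}},
\]
where $M$ carries the operators $\nabla_a=\hbar q_a\partial_{q_a}+h_a$. The specialized quantum $D$-module is $Q=\cO\otimes H^*_\TT(\tW)$ with the operators $\nabla_a=\hbar q_a\partial_{q_a}+c_a*$. The divisor classes $c_a$ and the normalization of the $h_a$ are given in \S\ref{sec:cohomology}. As in \cite{KMP21}, we change the signs of some $q_a$ if necessary, so that quantum multiplication has its poles at $q_a=q_b$. Both $M$ and $Q$ are modules over $\cR=\cO\otimes S[\hbar]$.

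We prove all three conjectures for this pair.

\begin{thm}
\label{thm:main}
There are isomorphisms
\begin{enumerate}
\item[(i)] $\CC[\fM_0^F]\cong H^*(\tW)$ of graded algebras;
\item[(ii)] $\cB_\hbar\cong H^*_\TT(\tW)$ of graded $S[\hbar]$-algebras, sending $h_a$ to $c_a$;
\item[(iii)] $M\cong Q$ of graded $\cR$-modules, commuting with the $\nabla_a$ and sending $1$ to $1$.
\end{enumerate}
\end{thm}

There are two ingredients. Let $E_a$ be the representation of $\g$ with highest weight $\lambda_a$, and let $E=E_1\otimes\dots\otimes E_k$. The set
\[
\Lambda=\{\bb=(\beta_1,\dots,\beta_k)\colon\beta_a\in W\lambda_a,\ \textstyle\sum\beta_a=\mu\}
\]
indexes both a basis of the weight space $E_\mu$ and the fixed points of $\tW$. The first ingredient controls the nilpotents in the fixed scheme.

\begin{thm}
\label{thm:bound}
We have $\dim\CC[\fM_0^F]\le\dim E_\mu$.
\end{thm}

The second computes the $J$-function of $\tW$ at the specialization used in $Q$. For $\bb\in\Lambda$ put $\mu_a=\beta_1+\dots+\beta_a$ and $n_{ab}=(\lambda_a,\lambda_b)-(\beta_a,\beta_b)$, and set
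\[
q^\bb=\prod_aq_a^{(\zeta/\hbar+\mu_{a-1},\,\beta_a)},\qquad
\chi_\bb=q^\bb\prod_{a<b}(1-q_a/q_b)^{-n_{ab}}.
\]
Let $S'$ be the localization of $S[\hbar]$ at $\hbar$ and the forms $(\zeta,\gamma)+n\hbar$, for roots $\gamma$ and integers $n$. We write $[[q]]$ for power series in the $q_a/q_{a+1}$. A \emph{solution} of $M$ or $Q$ is an $\cR$-linear map to a space of series which carries $\nabla_a$ to $\hbar q_a\partial_{q_a}$.

\begin{thm}
\label{thm:solutions}
For each $\bb\in\Lambda$ there is a solution $\theta_\bb\colon Q\to q^\bb S'[[q]]$ whose leading coefficient is restriction to the fixed point $\bb$, and $\theta_\bb(1)=\chi_\bb$.
\end{thm}

Theorem~\ref{thm:bound} gives (i) and (ii). The series $\chi_\bb$ are also characters of modules over $\cA_\hbar$, and this together with Theorem~\ref{thm:solutions} gives (iii).

\subsection*{Sources of the method, and remaining cases}
We prove Theorem~\ref{thm:bound} by removing one framing line at a time. The model is the recursion of De Concini--Procesi \cite{DP81} and Garsia--Procesi \cite{GP92} for Springer fibers in type $A$. Their filtration by powers of one variable becomes a filtration by Schubert classes of a minuscule flag variety. The main new step is Proposition~\ref{prop:lifting}, which lets us obtain all the required relations from the Cayley--Hamilton identity. Comparing the two sides inside a sum over fixed points is the strategy of \cite{KS22}, and comparing $D$-modules through characters goes back to \cite{KMP21}. Theorem~\ref{thm:solutions} depends on Danilenko's computation of the quantum connection of $\tW$ \cite{Dan22a,Dan22b} and on the integral formulas of Schechtman and Varchenko \cite{SV91}. Parts (i) and (ii) use neither.

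At $\hbar=0$, part (ii) supplies the first of the three steps proposed in \cite[\S1]{Set24}, for all pairs $(\cW,\fM_0)$ as above. We do not prove the other two steps, or \cite[Conj 1.4]{Set24} itself. We also do not treat the slices which have a symplectic resolution although $\lambda$ is not a sum of minuscule weights; the slices of type $E_8$ with a resolution are of this kind.

\section{Coordinate ring of $\fM_0^F$}
\label{sec:coordinate-ring}
This section proves Theorem~\ref{thm:bound}. After some invariant theory, we describe the functions attached to a single framing line (Propositions~\ref{prop:lifting} and~\ref{prop:flag}) and use them to filter the coordinate ring (Proposition~\ref{prop:recursion}). For the induction we allow $k=0$, and we allow $\mu$ to be any weight congruent to $\lambda$ modulo the root lattice.

\subsection{Invariant functions}
Let $P$ be the path algebra of the doubled Dynkin quiver, with idempotents $1_j$ and with paths composed like linear maps. Let $r_j\in1_jP1_j$ be the preprojective relation and $\Pi=P/(r_j)$ the preprojective algebra, which is finite-dimensional. Let $\mathbb M$ be the space of representations of $P$ on $\bigoplus V_j$, where $\dim V_j=v_j$, together with vectors $\iota_a\in V_{i_a}$ and covectors $\pi_a\in V_{i_a}^*$. With $\zeta_j=(\zeta,\alpha_j)$, the moment map equations are
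\begin{equation}
\label{eqn:moment}
\mathsf m_j:=r_j+\sum_{a\colon i_a=j}\iota_a\pi_a=\zeta_j.
\end{equation}
Let $\widetilde V_j$ be the sum of the spaces and framing lines adjacent to $j$; it has dimension $2v_j+(\mu,\alpha_j)$. With suitable signs, the arrows at $j$ form maps $\out_j\colon V_j\to\widetilde V_j$ and $\inn_j\colon\widetilde V_j\to V_j$ such that $\mathsf m_j=\inn_j\out_j$.

Let $\cA=\cA(\ula,\mu)$ be the algebra of $\prod\mathrm{GL}(V_j)$-invariant functions on the subscheme~\eqref{eqn:moment} of $\mathbb M\times\h$. It is zero by convention if some $v_j<0$. Linear functions on $\mathbb M$ have degree $1$ and those on $\h$ have degree $2$. By \cite{LP90}, $\cA$ is generated over $S$ by the functions $\tr p$ and $\pi_ap\iota_b$ for paths $p$. Thus the $F$-fixed subscheme has coordinate ring
\[
\cB=\cA/\langle\pi_ap\iota_b\colon a\ne b\rangle=\cA^0\Big/\sum_{a<b}\cA^{\varepsilon_a-\varepsilon_b}\cA^{\varepsilon_b-\varepsilon_a}.
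\]
Write $A(\ula,\mu)$ and $B(\ula,\mu)$ for the fibers at $\zeta=0$. For dominant $\mu$ these are $\CC[\fM_0]$ and $\CC[\fM_0^F]$; see \cite[\S2]{BL21}.

A solution of~\eqref{eqn:moment} is \emph{stable} if no nonzero $P$-submodule is killed by all the $\pi_a$. The moduli space $\fM_\h$ of stable solutions is smooth over $\h$. It is empty unless $\mu$ is a weight of the irreducible representation of highest weight $\lambda$. In that case all its fibers are nonempty and connected, of dimension $(\lambda,\lambda)-(\mu,\mu)$ \cite{Nak94,Nak98,CB01}.

Let $\cX_j$ be the span of the closed paths at $j$ of positive length and of the expressions $p\iota_a\pi_bp'$ which start and end at $j$. Its elements act on $V_j$.

\begin{lem}
\label{lem:kernel}
Let $d=\sum d_j\alpha_j$ with $d_j\in\ZZ_{\ge0}$. Extension by zero gives a surjection $A(\ula,\mu)\to A(\ula,\mu+d)$. Its kernel is generated by the coefficients of $z^m$ in $\det(1+zX)$, for all $j$, all $X\in\cX_j$ and all $m>v_j-d_j$.
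\end{lem}
\begin{proof}
By induction assume that $d=\alpha_j$ and $v_j>0$. Whatever the dimension vector, the invariants in the ideal of the equations $\mathsf m_l=0$ are generated by the $\tr(p\mathsf m_l)$ and the $\pi_ap\mathsf m_lp'\iota_b$. So it suffices to find the kernel for invariant functions on $\mathbb M$. After polarization, such functions are linear combinations of complete contractions of tensors. By the second fundamental theorem (see \cite{Pro76}), the kernel is spanned by contractions with an antisymmetrizer on $V_j^{\otimes v_j}$ inserted.

Follow the strands leaving the antisymmetrizer. Each returns to it along a path or ends at some $\pi_b$. The remaining incoming strands begin at vectors $\iota_a$, and we pair them with the strands of the second kind. The contraction is then, up to sign, a product of generators of the invariant ring with $\tr(\mathrm{Alt}\circ X_1\otimes\dots\otimes X_{v_j})$ for some $X_s\in\cX_j$. This last factor is a polarization of $\det X$.
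\end{proof}

\begin{lem}
\label{lem:reflection}
If $(\mu,\alpha_j)<0$, then $A(\ula,\mu)\to A(\ula,\mu+\alpha_j)$ is an isomorphism. In particular, $A(\ula,\mu)=\CC$ if $k=0$ and all $v_j\ge0$.
\end{lem}
\begin{proof}
The equation $\inn_j\out_j=0$ defines a reduced scheme \cite{DS81}, on which $\rk\inn_j+\rk\out_j\le\dim\widetilde V_j<2v_j$. Every $X\in\cX_j$ has the form $\inn_jY\out_j$, so $\det X=0$ on this scheme. Now apply Lemma~\ref{lem:kernel}. For the last claim, $-\sum v_j\alpha_j$ is dominant only when it is zero.
\end{proof}

\subsection{One framing line}
Fix a minuscule weight $\omega_i$. Let $\cD$ be the commutative $S$-algebra generated by symbols $[p]$, linear in $p\in1_iP1_i$, with relations
\begin{equation}
\label{eqn:D}
[pr_jp']-\zeta_j[pp']+\delta_{ij}[p][p']=0\qquad(p\in1_iP1_j,\ p'\in1_jP1_i).
\end{equation}
The degree of $[p]$ is the length of $p$ plus $2$. If $i_a=i$, then by~\eqref{eqn:moment} there is a homomorphism $\cD\to\cB$ with $[p]\mapsto\pi_ap\iota_a$.

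For $\beta\in W\omega_i$, write $\omega_i-\beta=\sum d_j(\beta)\alpha_j$ and
\[
\ell(\beta)=\sum_jd_j(\beta),\qquad\eu_\beta=\prod_{\gamma>0,\ (\beta,\gamma)=-1}(\zeta,\gamma).
\]
The product has $\ell(\beta)$ factors. The flag variety $G/P_i=\Gr^{\omega_i}$ has equivariant cohomology
\begin{equation}
\label{eqn:gkm}
H^*_T(G/P_i)=\{f\colon W\omega_i\to S\ \mid\ f(\beta)\equiv f(s_\gamma\beta)\bmod(\zeta,\gamma)\text{ for all }\beta,\gamma\}.
\end{equation}
It has an $S$-basis of Schubert classes $\sigma_\beta$ of degree $2\ell(\beta)$. They satisfy $\sigma_\beta(\beta)=\eu_\beta$, and $\sigma_\beta(\beta')=0$ for all $\beta'\ne\beta$ with $\ell(\beta')\le\ell(\beta)$.

For the data $(\omega_i,\beta)$ the map $\fM_\h\to\h$ is an isomorphism. Let $L_\beta$ be its tautological family. It consists of graded free $S$-modules $L_{\beta,j}$ of rank $d_j(\beta)$ and the framing $L_{\beta,\infty}=S$. We regard it as a representation of the quiver with one extra vertex $\infty$ and two extra arrows $\iota,\pi$. It defines a homomorphism $\ev_\beta\colon\cD\to S$ with $[p]\mapsto\pi p\iota$. By stability, the paths from $j$ to $\infty$ embed each fiber of $L_{\beta,j}$ in a sum of copies of $\CC$. Hence:
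\begin{equation}
\label{eqn:detect}\tag{$*$}
x\in L_{\beta,j}\text{ is divisible by }g\in S\text{ if its image under every path to $\infty$ is divisible by }g.
\end{equation}

\begin{lem}
\label{lem:walls}
Let $\beta\in W\omega_i$.
\begin{enumerate}
\item If $\gamma>0$ and $(\beta,\gamma)=-1$, then $\ev_\beta\equiv\ev_{\beta+\gamma}$ modulo $(\zeta,\gamma)$.
\item If $(\beta,\alpha_j)\ge0$, the map $\inn_j$ of $L_\beta$ is onto. If $(\beta,\alpha_j)=-1$, its cokernel is isomorphic to $S/\zeta_j$, and the kernel of the map from $L_\beta/\zeta_j$ to this cokernel is $L_{\beta+\alpha_j}/\zeta_j$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Take a generic $\zeta\in\gamma^\perp$. The unframed equations $r_j=\zeta_j$ have a unique simple solution $N$, of dimension $\gamma$ \cite{CB01}. Let $L'$ be the subrepresentation of the fiber $L_\beta(\zeta)$ generated by $\infty$. It is stable, hence simple, and the quotient is an iterated extension of copies of $N$. So $L'=L_{\beta+m\gamma}(\zeta)$ with $m\in\{0,1\}$. Consider the usual complex
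\[
\bigoplus_j\Hom(L'_j,N_j)\to N_i\oplus\bigoplus_{j\to l}\Hom(L'_j,N_l)\to\bigoplus_j\Hom(L'_j,N_j).
\]
Its outer cohomology groups $\Hom(L',N)$ and $\Hom(N,L')^*$ vanish. So its middle cohomology has dimension $(\beta+m\gamma,\gamma)=2m-1$, and $m=1$.

(2) The cokernel is killed by $\zeta_j$. Let $m$ be the dimension of its fiber at a point with $\zeta_j=0$. Replacing the space at $j$ by the image of $\inn_j$ gives a stable solution, so $\beta+m\alpha_j\in W\omega_i$. Also $\out_j$ is injective by stability, so $m\ge-(\beta,\alpha_j)$. These two conditions determine $m$. When $m=1$, the kernel is a family of stable solutions over $\alpha_j^\perp$, and so it is the tautological family.
\end{proof}

Let $\cN\subset\bigoplus_\beta L_\beta$ be the subrepresentation over $S$ generated by the vector $(1,\dots,1)$ at $\infty$. Then $\cN_\infty$ is the image of $\ev=(\ev_\beta)_\beta$. Let $\cN^n$ consist of the $x\in\cN$ with $x_\beta=0$ whenever $\ell(\beta)<n$.

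\begin{prop}
\label{prop:lifting}
The image of $\cN^n$ in $\bigoplus_{\ell(\beta)=n}L_\beta$ is $\bigoplus_{\ell(\beta)=n}\eu_\beta L_\beta$.
\end{prop}
\begin{proof}
The image lies in this sum by Lemma~\ref{lem:walls}(1) and~\eqref{eqn:detect}. We prove surjectivity by induction on $n$, the case $n=0$ being clear. By the graded Nakayama lemma we may work modulo the images of all arrows. For $n>0$ the map $\pi$ of $L_\beta$ is onto, by stability. So it suffices to show, for each vertex $j\neq\infty$, that the map
\begin{equation}
\label{eqn:top}
\cN^n_j\to\bigoplus_{\ell(\beta)=n,\ (\beta,\alpha_j)=-1}\operatorname{coker}(\inn_j\text{ on }L_\beta),\qquad x\mapsto(x_\beta/\eu_\beta)_\beta
\end{equation}
is onto.

Fix $\beta$ in this sum and put $\beta'=\beta+\alpha_j$. Choose $u\in L_{\beta,j}$ generating the cokernel. Lemma~\ref{lem:walls}(2) identifies $\widetilde L_{\beta,j}$ with $\widetilde L_{\beta',j}$ modulo $\zeta_j$. Let $\tilde u\in\widetilde L_{\beta',j}$ be congruent to $\out_ju$. Then $\inn_j\tilde u$ is divisible by $\zeta_j$. As $\inn_j$ is onto for $L_{\beta'}$, we can change $\tilde u$ by a multiple of $\zeta_j$ so that $\inn_j\tilde u=0$.

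By induction there is $x\in\widetilde\cN_j^{\,n-1}$ with $x_{\beta'}=\eu_{\beta'}\tilde u$ whose other components of length $n-1$ vanish. Then $\inn_jx\in\cN^n_j$. By Lemma~\ref{lem:walls}(1) and~\eqref{eqn:detect}, we have $x_\beta\equiv x_{\beta'}$ modulo $\zeta_j$. Thus $x_\beta=\eu_{\beta'}\out_ju+\zeta_jy$ for some $y$, and
\[
\inn_jx_\beta=\zeta_j(\eu_{\beta'}u+\inn_jy).
\]
Now $\eu_\beta=\zeta_j\,s_j(\eu_{\beta'})$, and $s_j(\eu_{\beta'})$ and $\eu_{\beta'}$ have the same nonzero image in the domain $S/\zeta_j$. Hence $\inn_jx_\beta/\eu_\beta$ has the same class as $u$ in the cokernel. For any other $\beta_1$ in~\eqref{eqn:top} we have $x_{\beta_1+\alpha_j}=0$, and the same computation gives the class zero.
\end{proof}

\begin{prop}
\label{prop:flag}
The map $\ev$ is an isomorphism $\cD\to H^*_T(G/P_i)$.
\end{prop}
\begin{proof}
The image lies in~\eqref{eqn:gkm} by Lemma~\ref{lem:walls}(1). If a class vanishes at all points of length less than $n$, its value at each point $\beta$ of length $n$ is divisible by $\eu_\beta$. So Proposition~\ref{prop:lifting} at the vertex $\infty$ gives surjectivity, by descending induction on $n$. We check in Appendix~\ref{appendix} that $\cD$ is a free $S$-module of rank at most $|W\omega_i|$, which gives injectivity.
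\end{proof}

At $\zeta=0$ all the functions $\pi p\iota$ vanish on $L_\beta$, since they have positive degree. Stability forces $\iota=0$ there, so $\overline L_\beta=\bigoplus_{j\ne\infty}L_{\beta,j}(0)$ is a $\Pi$-module.

\begin{lem}
\label{lem:regular}
A generic element of the radical of $1_j\Pi1_j$ acts on $\overline L_{\beta,j}$ with a single Jordan block.
\end{lem}
\begin{proof}
It suffices to show that $\overline L_{\beta,j}$ is uniserial over the local algebra $1_j\Pi1_j$. Indeed, a generic element then maps each layer of the radical filtration onto the next. Suppose that $C_1$ and $C_2$ are incomparable submodules. Let $C\subset\overline L_\beta$ be the largest $\Pi$-submodule whose component at $j$ is $C_1\cap C_2$. The socle of $\overline L_\beta/C$ is concentrated at $j$. It meets the images of both $C_1$ and $C_2$, so its dimension is at least $2$. Every submodule of $\overline L_\beta$ is stable, so two elements of $W\omega_i$ differ by $2\alpha_j$. This is impossible for a minuscule weight.
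\end{proof}

\subsection{Removing a framing line}
Write $\ula'=(\lambda_1,\dots,\lambda_{k-1})$.

\begin{prop}
\label{prop:recursion}
For every $\mu$, we have $\dim B(\ula,\mu)\le\sum_{\beta\in W\lambda_k}\dim B(\ula',\mu-\beta)$.
\end{prop}
\begin{proof}
Take $i=i_k$, and map $\cD=H^*_T(G/P_i)$ to $B=B(\ula,\mu)$ using the last framing line. Let $B^n$ be the ideal generated by the $\sigma_\beta$ with $\ell(\beta)\ge n$. This filtration is finite, and $B^1B^n\subset B^{n+1}$ for reasons of degree. The ideal $B^1$ is generated by the $\pi_kp\iota_k$, so $B/B^1$ is obtained by setting $\iota_k=\pi_k=0$. In other words $B/B^1=B(\ula',\mu-\lambda_k)$, with the same dimension vector $(v_j)$.

As a module over this ring, $B^n/B^{n+1}$ is generated by the classes $\bar\sigma_\beta$ with $\ell(\beta)=n$. We claim that the action on $\bar\sigma_\beta$ factors through $B(\ula',\mu-\beta)$, which proves the proposition. By Lemma~\ref{lem:kernel}, we must show that
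\begin{equation}
\label{eqn:degree}
\deg_z\big(\det(1+zX)\,\bar\sigma_\beta\big)\le v_j-d_j(\beta)
\end{equation}
for every $X\in\cX_j$ which involves only the first $k-1$ framing lines. We may assume that $d=d_j(\beta)$ is positive. Let $\bar X\in1_jP1_j$ be the part of $X$ without framing. Since~\eqref{eqn:degree} is a closed condition on $X$, Lemma~\ref{lem:regular} lets us assume that $\bar X$ has a single Jordan block on $\overline L_{\beta,j}$. By stability, there are then $u\in\overline L_{\beta,j}$ and $p\in1_iP1_j$ such that
\[
g(z)=\pi p(1+z\bar X)^{-1}u\in\CC[z]
\]
has degree exactly $d-1$.

Lift $u$ to $\hat u\in L_{\beta,j}$. By Proposition~\ref{prop:lifting}, some element of $\cN^n_j$ has $\beta$-component $\eu_\beta\hat u$ and no other nonzero component of length $n$. Write it as $\sum_sf_sp_s\iota$, with $f_s\in\cD$ and $p_s\in1_jP1_i$. For each $m$, the class
\[
\sum_sf_s[p\bar X^mp_s]-(\pi p\bar X^m\hat u)\,\sigma_\beta\in\cD
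\]
vanishes at all points of length at most $n$, so its image lies in $B^{n+1}$.

In $B$ we have $\pi_kpX^mp_s\iota_k=[p\bar X^mp_s]$, because every other term has a factor $\pi_kp'\iota_a$ with $a<k$. Therefore
\[
\sum_sf_s\,\pi_kp\,\operatorname{adj}(1+zX)\,p_s\iota_k\equiv g(z)\det(1+zX)\,\sigma_\beta\pmod{B^{n+1}}.
\]
The adjugate matrix has degree at most $v_j-1$ in $z$. Since $g$ has complex coefficients and degree $d-1$, this proves~\eqref{eqn:degree}.
\end{proof}

\begin{thmbound}
For dominant $\mu$, we have $\dim B(\ula,\mu)\le\dim E_\mu$.
\end{thmbound}
\begin{proof}
We use induction on $k$, the case $k=0$ being clear. Let $\beta\in W\lambda_k$. Then $\mu'=\mu-\beta$ satisfies $(\mu',\gamma)\ge-1$ for all $\gamma>0$, a condition familiar from \cite{Bro93}. If $(\mu',\alpha_j)=-1$, then $\mu'+\alpha_j=s_j\mu'$ satisfies the same condition. Repeated use of Lemma~\ref{lem:reflection} therefore lets us replace $\mu'$ by its dominant $W$-conjugate in $B(\ula',\mu')$. Hence $\dim B(\ula',\mu-\beta)\le\dim(E_1\otimes\dots\otimes E_{k-1})_{\mu-\beta}$. Sum over $\beta$ and apply Proposition~\ref{prop:recursion}.
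\end{proof}

\section{Cohomology of $\tW$}
\label{sec:cohomology}
Here we deduce parts (i) and (ii) of Theorem~\ref{thm:main} by realizing both sides as algebras of functions on $\Lambda$. From now on $\mu$ is dominant.

\subsection{Restriction to fixed points}
The convolution variety $\widetilde\Gr$ consists of the chains $(y_0=t^0,y_1,\dots,y_k)$ in the affine Grassmannian with $y_{a-1},y_a$ in relative position $\lambda_a$. The fixed point $\bb\in\Lambda$ is the chain $y_a=t^{\mu_a}$. We choose the equivariant parameters so that the basic ample rational line bundle has weight $(\zeta,\eta)+\frac\hbar2(\eta,\eta)$ at $t^\eta$. Let $\mathcal L_a$ be its pullback by $y_a$, and put $c_a=c_1(\mathcal L_a)-c_1(\mathcal L_{a-1})-\frac\hbar2(\lambda_a,\lambda_a)$. Then
\begin{equation}
\label{eqn:weights}
c_a|_\bb=(\zeta+\hbar\mu_{a-1},\beta_a).
\end{equation}

The tangent weights of $\widetilde\Gr$ at $\bb$ are the $(\zeta+\hbar\mu_{a-1},\gamma)$ for roots $\gamma$ with $(\beta_a,\gamma)=1$. The weights normal to $\tW$ are the $(\zeta,\gamma)+n\hbar$ with $0\le n<(\mu,\gamma)$. For each $\gamma>0$, match the remaining ascents of the sequence $a\mapsto(\mu_a,\gamma)$ with its descents. This shows that the tangent weights of $\tW$ are
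\begin{equation}
\label{eqn:tangent}
(\zeta+\hbar\mu_a,\gamma)\quad\text{and}\quad-(\zeta+\hbar\mu_{a-1},\gamma),\qquad\text{for }\gamma>0\text{ with }(\beta_a,\gamma)=-1.
\end{equation}

\begin{lem}
\label{lem:cohomology}
The ring $H^*_\TT(\tW)$ is free of rank $|\Lambda|$ over $S[\hbar]$. Its reduction $H^*_T(\tW)$ modulo $\hbar$ is the image of the restriction map
\[
H^*_T(G/P_{i_1})\otimes_S\dots\otimes_SH^*_T(G/P_{i_k})\to S^\Lambda.
\]
It equals $S^\Lambda$ away from the root hyperplanes, and it is generated by the $c_a$ at the generic point of each root hyperplane.
\end{lem}
\begin{proof}
The point $t^\mu$ has an open neighborhood in $\overline\Gr{}^\lambda$ which is contracted to it by a one-parameter subgroup of $\TT$. Its preimage in $\widetilde\Gr$ is smooth and, like $\tW$, retracts to the projective fiber over $t^\mu$. Its cohomology is therefore pure, so $H^*(\widetilde\Gr)\to H^*(\tW)$ is onto. In particular $\tW$ has no odd cohomology, and the equivariant restriction is a surjection of free modules.

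Identify the affine Grassmannian with the group of based polynomial loops in a compact form of $G$. Taking partial products is then a homeomorphism $\prod G/P_{i_a}\to\widetilde\Gr$, equivariant for the compact form of $T$. With the localization theorem, this proves all but the last claim. Two distinct elements of $W\omega_i$ agree on $\gamma^\perp$ only if they are exchanged by $s_\gamma$, and then they differ by $\pm\gamma$. So the function $\beta\mapsto(\zeta,\beta)$ generates~\eqref{eqn:gkm} at the generic point of $\gamma^\perp$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
The quotient of $B(\ula,\mu)$ by all the $\pi_ap\iota_a$ is the unframed algebra, which is $\CC$ by Lemma~\ref{lem:reflection}. So these functions generate $\cB$ over $S$. Evaluation on the families $L_\bb=\bigoplus_aL_{\beta_a}$ gives a homomorphism $\cB\to S^\Lambda$. By Proposition~\ref{prop:flag} and Lemma~\ref{lem:cohomology}, its image is $H^*_T(\tW)$, which is free of rank $|\Lambda|$. By Theorem~\ref{thm:bound}, the graded $S$-module $\cB$ is generated by $|\Lambda|$ elements. Hence
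\begin{equation}
\label{eqn:equivariant}
\cB\cong H^*_T(\tW),
\end{equation}
and (i) follows on setting $\zeta=0$.
\end{proof}

\subsection{Quantization}
Let $\cA_\hbar$ be the quantum Hamiltonian reduction of the Weyl algebra of $\mathbb M$, with respect to the Weyl-ordered moment map, at the parameter $\zeta'=\zeta+\hbar\mu/2$. Then $\cA_\hbar/\hbar=\cA$ and $\cB_\hbar/\hbar=\cB$. Let $h_a'$ be the Weyl-ordered element $(\zeta',\lambda_a)-\pi_a\iota_a$, and put
\[
h_a=h_a'-\frac\hbar2\Big(\sum_{b\ge a}(\lambda_a,\lambda_b)-\sum_{b<a}(\lambda_a,\lambda_b)\Big).
\]
The weight space $\cA_\hbar^\kappa$ is defined by $[h_a,x]=\hbar\kappa_ax$. The next construction is standard; compare \cite[\S5]{BLPW16} and \cite{KMP21}.

\begin{lem}
\label{lem:traces}
For each $\bb\in\Lambda$ there is a solution $\tau_\bb\colon M\to q^\bb S[\hbar][[q]]$ with $\tau_\bb(1)=\chi_\bb$. Its leading coefficient is a graded algebra homomorphism $\cB_\hbar\to S[\hbar]$, which sends $h_a$ to $c_a|_\bb$ and reduces modulo $\hbar$ to evaluation on $L_\bb$.
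\end{lem}
\begin{proof}
The family $L_\bb$ is an $F$-fixed section of $\fM_\h$. The tangent complex shows that its normal bundle has the weights $\varepsilon_a-\varepsilon_b$, for $a\ne b$, with multiplicities
\[
(\lambda_a,\lambda_b-\beta_b)+(\lambda_b,\lambda_a-\beta_a)-(\lambda_a-\beta_a,\lambda_b-\beta_b)=n_{ab}.
\]
Reduction on the stable locus quantizes $\fM_\h$, and $\cA_\hbar$ maps to the completion of this quantization along the section. The anti-involution of the Weyl algebra which fixes $\mathbb M^*$ and $\zeta'$ and negates $\hbar$ acts on the completion, and it fixes $h_a'$. By the equivariant formal Darboux theorem, the completion is a completed Weyl algebra over $S[[\hbar]]$. We may choose generators $x_s,y_s$ with $[y_s,x_s]=\hbar$ which are homogeneous, are fixed by the anti-involution, and have weights $\kappa_s,-\kappa_s$ with $\kappa_s\in\Sigma$.

The element $h_a'-\frac12\sum_s\kappa_{s,a}(x_sy_s+y_sx_s)$ is central, has degree $2$, and is fixed by the anti-involution. So it is a linear function of $\zeta'$. Taking the trace of~\eqref{eqn:moment} on $L_{\beta_a}$ gives $\pi_a\iota_a=(\zeta,\lambda_a-\beta_a)$, so this function is $(\zeta',\beta_a)$. Hence $h_a'$ acts on the vector $1$ of the Fock module of series in the $x_s$ by
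\[
(\zeta',\beta_a)+\frac\hbar2\Big(\sum_{b>a}n_{ab}-\sum_{b<a}n_{ab}\Big),
\]
and $h_a$ acts by~\eqref{eqn:weights}. Let $\tau_\bb(x)$ be the trace of $x\prod q_a^{h_a/\hbar}$ on the Fock module, taken weight space by weight space. Its coefficients are polynomial in $\hbar$ by homogeneity. Cyclicity of the trace gives the relations of $M$, and the other claims follow from the construction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Lemma~\ref{lem:traces} gives a homomorphism $\cB_\hbar\to S[\hbar]^\Lambda$ which reduces modulo $\hbar$ to the embedding given by~\eqref{eqn:equivariant}. Since $\cB_\hbar$ is generated as a module by $|\Lambda|$ elements, it is free and this homomorphism is injective. Thus $\cB_\hbar$ and $H^*_\TT(\tW)$ are free graded submodules of full rank in $S[\hbar]^\Lambda$, and it suffices to compare them at homogeneous primes of height one.

Each such prime lies in a prime $(\hbar,\mathfrak p)$, where $\mathfrak p\subset S$ has height one. Localize there and apply Nakayama's lemma and Lemma~\ref{lem:cohomology}. If $\mathfrak p$ is not generated by a root, both subalgebras become the whole algebra of functions on $\Lambda$. If it is, both are generated by the functions~\eqref{eqn:weights}.
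\end{proof}

\section{Quantum connection of $\tW$}
\label{sec:quantum}
This section proves Theorem~\ref{thm:solutions}. We identify integration over $\tW$ with a Whittaker functional (Proposition~\ref{prop:whittaker}), and then apply that functional to integral solutions of the Knizhnik--Zamolodchikov equations.

\subsection{Danilenko's formula}
Let $e_\gamma,f_\gamma$ be Chevalley root vectors for $\gamma>0$, with $(e_\gamma,f_\gamma)=1$. Let $u_\beta$ be a weight basis of $E_a$ in which the simple root vectors have entries $0$ and $1$; all root vectors then have entries $0,\pm1$. Put $u_\bb=u_{\beta_1}\otimes\dots\otimes u_{\beta_k}$. Write $\Omega_{ab}$ for the Casimir tensor acting on the factors $a$ and $b$, and set
\[
\Omega^-_{ab}=\sum_{\gamma>0}f_\gamma^{(a)}e_\gamma^{(b)},\qquad\overline\Omega_{ab}=\Omega_{ab}-(\lambda_a,\lambda_b).
\]
Let $\FF$ be the fraction field of $S[\hbar]$. Let $\Stab(\bb)$ be the stable envelope \cite{MO19} for the chamber in which the weights $(\zeta+\hbar\mu_a,\gamma)$ of~\eqref{eqn:tangent} attract. These classes lie in $H^*_\TT(\tW)$, and their restrictions to fixed points form a triangular matrix. Up to sign, $\Stab(\bb)|_\bb$ is the product of the repelling weights. In our normalization, Danilenko's theorem reads as follows.

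\begin{thm}[{\cite{Dan22a,Dan22b}}]
\label{thm:danilenko}
For a suitable choice of signs, the isomorphism $E_\mu\otimes\FF\to H^*_\TT(\tW)\otimes_{S[\hbar]}\FF$ given by $u_\bb\mapsto\pm\Stab(\bb)$ identifies classical and quantum multiplication by $c_a$ with
\[
c_a=\zeta^{(a)}+\hbar\sum_{b<a}\Omega_{ab}-\hbar\sum_{b\ne a}\Omega^-_{ab},\qquad
c_a*=c_a+\hbar\sum_{b\ne a}\frac{q_{\min(a,b)}}{q_a-q_b}\,\overline\Omega_{ab}.
\]
\end{thm}

\begin{example}
For $\g=\mathfrak{sl}_2$, $k=2$ and $\mu=0$, we have $\tW=T^*\mathbb P^1$. The two tangent weights at a fixed point add up to $-\hbar$, and $\overline\Omega_{12}$ is the operator $y\mapsto[\mathbb P^1]\int_{\mathbb P^1}y$. Here $\chi_\bb=q^\bb/(1-q_1/q_2)$ is, up to a monomial, the character of a Verma module of $\mathfrak{sl}_2$.
\end{example}

Let $\rho$ be half the sum of the positive roots and put $\nu=\zeta/\hbar-\rho$. Let $Z_\nu$ be the Verma module over $\FF$ with highest weight vector $u_\nu$, regarded as the tensor factor with index $0$. Taking the coefficient of $u_\nu$ identifies the singular vectors of weight $\nu+\mu$ in $Z_\nu\otimes E$ with $E_\mu\otimes\FF$. We use both identifications without further notation. On singular vectors $e_\gamma^{(0)}=-\sum_{b\ge1}e_\gamma^{(b)}$, while $\sum_\gamma f_\gamma e_\gamma$ acts on $u_\beta\in E_a$ by $\ell(\beta)=(\rho,\lambda_a-\beta)$. It follows that
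\begin{equation}
\label{eqn:kz}
\hbar^{-1}c_a=(\rho,\lambda_a)+\sum_{0\le b<a}\Omega_{ab}.
\end{equation}

\subsection{Integration and the Whittaker functional}
Let $\psi_\nu$ be the linear form on $Z_\nu$ with $\psi_\nu(u_\nu)=1$ and $\psi_\nu\circ f_{\alpha_j}=\psi_\nu$ for all $j$. Let $u_{\lambda_a}^*$ be the coefficient of the highest weight vector in $E_a$, and put
\[
\Wh=\psi_\nu\otimes u_{\lambda_1}^*\otimes\dots\otimes u_{\lambda_k}^*.
\]
Write $\int$ for integration over $\tW$, defined by localization. Put $|v|=\sum v_j$ and $\eu_\bb=\prod_a\eu_{\beta_a}$. The following lemma frees us from tracking the signs in Theorem~\ref{thm:danilenko}.

\begin{lem}
\label{lem:signs}
Up to an overall sign, there is at most one linear map $y\colon E_\mu\to\CC(\h)$ which kills the images of all $\overline\Omega_{ab}$ and satisfies $y(u_\bb)=\pm1/\eu_\bb$ for all $\bb$.
\end{lem}
\begin{proof}
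Fix $\bb$ and $a\ne b$, and put $\eta=\beta_a-\beta_b$. Every root pairs with $\eta$ to at most $2$. Let $\Gamma$ be the set of roots for which equality holds; any two of them have nonnegative inner product. For $\gamma\in\Gamma$, let $\bb^\gamma\in\Lambda$ be obtained by replacing $\beta_a,\beta_b$ with $\beta_a-\gamma,\beta_b+\gamma$. Then
\[
\overline\Omega_{ab}u_\bb=-n_{ab}u_\bb+\sum_{\gamma\in\Gamma}\pm u_{\bb^\gamma}.
\]
We view roots as linear functions on $\h$. A positive root $\delta$ occurs in $\eu_\bb$ with exponent $\frac12\sum_c(\beta_c,\delta)^2-\frac12(\mu,\delta)$. Passing to $\bb^\gamma$ changes this by $(\gamma,\delta)(\gamma-\eta,\delta)$. On the roots with $(\gamma,\delta)=1$, the involution $\delta\mapsto\gamma-\delta$ replaces $(\eta,\delta)$ by $2-(\eta,\delta)$. Hence $\eu_\bb/\eu_{\bb^\gamma}=\pm R_\gamma$, and the condition on $y$ becomes
\begin{equation}
\label{eqn:signs}
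n_{ab}=\sum_{\gamma\in\Gamma}\epsilon_\gamma R_\gamma,\qquad\text{where }R_\gamma=\prod_{\delta\in\Gamma,\ (\gamma,\delta)=1}\frac\delta{\delta-\gamma}.
\end{equation}
Here $\epsilon_\gamma=\pm1$ records the relative sign of $y$ at $\bb$ and $\bb^\gamma$.

Let $\Gamma_0\subset\Gamma$ be a maximal orthogonal subset. No denominator $\delta-\gamma$ lies in its span. Otherwise this root would be $\frac12(\pm\gamma_1\pm\gamma_2\pm\gamma_3\pm\gamma_4)$ with $\gamma_s\in\Gamma_0$, and reflections would produce a root whose pairing with $\eta$ is $4$. So we may restrict~\eqref{eqn:signs} to $\Gamma_0^\perp$. There $R_\gamma$ is $1$ for $\gamma\in\Gamma_0$ and $0$ otherwise, and we get $n_{ab}=\sum_{\gamma\in\Gamma_0}\epsilon_\gamma$. On the other hand $\beta_b+\sum_{\Gamma_0}\gamma$ lies in $W\lambda_b$, and pairing it with $\beta_a$ gives $|\Gamma_0|\le n_{ab}$. Thus $\epsilon_\gamma=1$ on $\Gamma_0$, and so on all of $\Gamma$.

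It remains to see that the moves $\bb\to\bb^\gamma$ connect $\Lambda$. Two tuples which agree on $\gamma^\perp$ are connected by moves for $\pm\gamma$. By Lemma~\ref{lem:cohomology}, the indicator function of a connected component therefore lies in $H^*_T(\tW)$ at every prime of height one. By freeness it lies in $H^0_T(\tW)=\CC$.
\end{proof}

\begin{prop}
\label{prop:whittaker}
We have $\Wh=\pm\hbar^{|v|}\int$ on $E_\mu\otimes\FF$.
\end{prop}
\begin{proof}
For $\beta\in W\lambda_a$, let $s\in Z_\nu\otimes E_a$ be the singular vector of weight $\nu+\beta$ with leading term $u_\nu\otimes u_\beta$. Write $(\psi_\nu\otimes1)s=\sum y_{\beta'}u_{\beta'}$. The Casimir tensor acts on $s$ by $(\nu+\rho,\beta)-(\rho,\lambda_a)$. Apply $\psi_\nu\otimes1$ to this equation, and use that $\psi_\nu\circ f_\gamma=0$ for nonsimple $\gamma$. The result is
\[
(\nu+\rho+\beta,\ \beta-\beta')\,y_{\beta'}=\sum_jy_{\beta'-\alpha_j},\qquad y_\beta=1.
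\]
The equivariant Chevalley formula for $G/P_{i_a}$ gives the same recursion for the values $\sigma_{\beta'}(\beta)$, evaluated at the point $-(\nu+\rho+\beta)$. Since $\sigma_{\lambda_a}=1$, we get $y_{\lambda_a}=\pm1/\eu_\beta(\nu+\rho+\beta)$. The form $\psi_\nu\otimes u_{\lambda_a}^*$ is fixed by every $f_{\alpha_j}$. So it pulls back to $y_{\lambda_a}\psi_{\nu+\beta}$ under the map $Z_{\nu+\beta}\to Z_\nu\otimes E_a$ defined by $s$.

Composing the maps $Z_{\nu+\mu_a}\to Z_{\nu+\mu_{a-1}}\otimes E_a$ gives a singular vector $\phi_\bb$, in which $u_\bb$ has coefficient $1$, and
\[
\Wh(\phi_\bb)=\pm\hbar^{|v|}\big/\textstyle\prod_a\eu_{\beta_a}(\zeta+\hbar\mu_a).
\]
By~\eqref{eqn:kz}, $\phi_\bb$ is an eigenvector of the $c_a$ with the eigenvalues~\eqref{eqn:weights}. It is therefore a multiple of the class of the fixed point $\bb$. By triangularity of the stable basis, the multiple is $\pm1$ over the product of the attracting weights. Comparing with~\eqref{eqn:tangent}, we find that $\Wh(\phi_\bb)=\pm\hbar^{|v|}\int\phi_\bb$, with a sign which might depend on $\bb$.

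At $\hbar=0$ the $c_a$ are diagonal with simple joint spectrum, so $\phi_\bb$ specializes to $u_\bb$. Thus $\int$ and $\hbar^{-|v|}\Wh$ both specialize to maps with values $\pm1/\eu_\bb$. Both kill the image of $\overline\Omega_{ab}$. For $\Wh$ this holds because $\overline\Omega_{ab}$ is zero on the highest weight space of $E_a\otimes E_b$. For $\int$ it holds because $c_a*$ is self-adjoint and $c_a*1=c_a$. By Lemma~\ref{lem:signs}, the sign does not depend on $\bb$.
\end{proof}

\subsection{Solutions by residues}
Put $q_0=0$ and $\lambda_0=\nu$. Take variables $t_1,\dots,t_{|v|}$ and simple roots $\alpha(s)$ with sum $\lambda-\mu$, and set
\begin{align*}
\Phi&=\prod_{0\le a<b\le k}(q_b-q_a)^{(\lambda_a,\lambda_b)}\prod_{s,\ 0\le a\le k}(t_s-q_a)^{-(\alpha(s),\lambda_a)}\prod_{s<s'}(t_s-t_{s'})^{(\alpha(s),\alpha(s'))},\\
\omega&=\sum\ \bigotimes_{a=0}^k\frac{f_{\alpha(s_1)}\cdots f_{\alpha(s_n)}u_{\lambda_a}}{(t_{s_1}-t_{s_2})\cdots(t_{s_{n-1}}-t_{s_n})(t_{s_n}-q_a)}.
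\end{align*}
The sum runs over the ways to distribute the indices $s$ into $k+1$ ordered lists, and $(s_1,\dots,s_n)$ denotes the list with number $a$. The theorem of Schechtman and Varchenko \cite{SV91} says that the integral of $\Phi\,\omega\,dt$ over a locally constant family of twisted cycles is a singular vector which solves the equations
\begin{equation}
\label{eqn:rational-kz}
\partial_{q_a}\Psi=\sum_{0\le b\le k,\ b\ne a}\frac{\Omega_{ab}}{q_a-q_b}\Psi.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:solutions}]
For each $a\ge1$, choose a sequence of simple roots whose successive subtraction leads from $\lambda_a$ to $\beta_a$ inside $W\lambda_a$. Assign the variables $t_s$ to these roots. Let the variables of the sequence with number $a$ run over small circles about $q_a$ of increasing radii. All exponents involving the $t_s$ are integers, except those at $t_s=0$. Hence this torus is a twisted cycle, and the integral $\oint$ over it is an iterated residue. By Theorem~\ref{thm:danilenko} and equations~\eqref{eqn:kz} and~\eqref{eqn:rational-kz}, the vector
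\[
\Psi=\prod_{a\ge1}q_a^{(\rho,\lambda_a)}\prod_{1\le a<b}(1-q_a/q_b)^{-(\lambda_a,\lambda_b)}\oint\Phi\,\omega\,dt
\]
satisfies $\hbar q_a\partial_{q_a}\Psi=c_a*\Psi$. The coordinates of $\Psi/\chi_\bb$ in the stable basis are polynomial in $\nu$, and they are rational in the $q_a$ with poles only at $q_a=0$ and $q_a=q_b$.

Only the terms in which every index lies in the list with number $0$ contribute to $\Wh(\omega)$. Summing over the orders of that list gives $\Wh(\omega)=\prod_st_s^{-1}$. In $\Phi\prod t_s^{-1}$, the innermost variable about $q_a$ has a simple pole, because its root $\alpha$ satisfies $(\alpha,\lambda_a)=1$. The residue is $\pm q_a^{-1}$ times an integrand of the same form, with $\lambda_a$ replaced by $\lambda_a-\alpha$. After all the residues are taken, we are left with a nonzero constant times
\[
\prod_{a\ge1}q_a^{(\nu,\beta_a)-(\rho,\lambda_a-\beta_a)}\prod_{1\le a<b}(q_b-q_a)^{(\beta_a,\beta_b)}.
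\]
So $\Wh(\Psi)$ is a nonzero constant times $\chi_\bb$. By Proposition~\ref{prop:whittaker}, we can rescale $\Psi$ by a constant and a power of $\hbar$ so that $\int\Psi=\chi_\bb$.

Put $\theta_\bb(y)=\int y\Psi$. This is a solution because $c_a*$ is self-adjoint, and its coefficients lie in $S'$ by~\eqref{eqn:tangent}. Finally, expand $\Psi=q^\bb\sum_\kappa\Psi_\kappa q^\kappa$ as a Laurent series in the $q_a/q_{a+1}$. If $\kappa$ is minimal with $\Psi_\kappa\ne0$, then $\Psi_\kappa$ is an eigenvector of the $c_a$ with eigenvalues $c_a|_\bb+\hbar\kappa_a$. The eigenvalues~\eqref{eqn:weights} of different fixed points already differ at $\hbar=0$. So $\kappa=0$, and $\Psi_0$ is a multiple of the class of $\bb$. The multiple is $1$ because $\int\Psi=\chi_\bb$.
\end{proof}

\section{Graded traces of $\cA_\hbar$}
\label{sec:traces}
The solutions $\tau_\bb$ and $\theta_\bb$ agree on $1$, and this identifies $M$ with $Q$ generically. We finish by showing that the identification has no zeros or poles.

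\begin{thmquantum}
There is an isomorphism $M\cong Q$ of graded $\cR$-modules which commutes with the $\nabla_a$ and sends $1$ to $1$.
\end{thmquantum}
\begin{proof}
Modulo $\zeta$ and $\hbar$, the relations of $M$ read $(1-q^\kappa)xy=0$. Since $1-q^\kappa$ is invertible for $\kappa=\varepsilon_a-\varepsilon_b$, this reduction of $M$ is $\cO\otimes B(\ula,\mu)$. By the graded Nakayama lemma, lifts of a homogeneous basis of $\cB_\hbar$ generate $M$ over $\cR$. Give $Q$ the corresponding basis under Theorem~\ref{thm:main}(ii).

The maps $\tau=(\tau_\bb/q^\bb)_\bb$ and $\theta=(\theta_\bb/q^\bb)_\bb$ are then given by square matrices over $S'[[q]]$. They have the same constant term, the matrix of restriction to fixed points, and this is invertible over $S'$. Hence $M$ is free, $\tau$ and $\theta$ are injective, and both matrices are invertible over $S'[[q]]$.

Let $M^\circ\subset M$ and $Q^\circ\subset Q$ be the submodules generated by $1$ under $\cR$ and the $\nabla_a$. By Lemma~\ref{lem:traces} and Theorem~\ref{thm:solutions}, they have the same image under $\tau$ and $\theta$. So $\varphi=\theta^{-1}\tau$ is a graded isomorphism $M^\circ\to Q^\circ$ which commutes with the $\nabla_a$ and sends $1$ to $1$.

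On the locus in $\Spec\cR$ where $\hbar$ and all $q_a/q_{a+1}$ vanish, both $M$ and $Q$ become $H^*_T(\tW)$, with $\nabla_a$ acting by $c_a$. This locus is a copy of $\h$. By Lemma~\ref{lem:cohomology} and Nakayama's lemma, $M^\circ=M$ and $Q^\circ=Q$ on an open set $U\subset\Spec\cR$ which contains the generic point of every root hyperplane in it. Thus $\varphi$ is a matrix of rational functions, invertible on $U$. As $\cR$ is factorial, it suffices to show that $\varphi$ and $\varphi^{-1}$ have no pole along any irreducible polynomial $g$ which is not a unit in $\cR$. There are three cases.

If $g$ is $\hbar$, a form $(\zeta,\gamma)+n\hbar$, or a coordinate $q_a/q_{a+1}$, then its zero set meets $U$, and there is no pole.

If $g$ is any other irreducible element of $S[\hbar]$, then it remains prime in $S'$. A polynomial which is divisible by $g$ in $S'[[q]]$ is divisible by $g$ as a polynomial. The entries of $\varphi^{\pm1}$ lie in $S'[[q]]$, so their reduced denominators are prime to $g$.

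In the remaining case, $g$ is not a monomial in $q$ times an element of $S[\hbar]$. So $\hbar q_a\partial_{q_a}g$ is prime to $g$ for some $a$, and this derivation raises the order of any pole along $g$. But $\varphi$ commutes with $\nabla_a$, so the entries of $\hbar q_a\partial_{q_a}\varphi$ are $\cR$-linear combinations of the entries of $\varphi$. Hence $\varphi$ has no pole along $g$, and the same argument applies to $\varphi^{-1}$.
\end{proof}

\appendix
\section{The algebra $\cD$ is a complete intersection}
\label{appendix}
We prove the fact used in Proposition~\ref{prop:flag}. Unmarked tensor products are over the span of the idempotents $1_j$, and $P_1$ is the span of the arrows. We need Schofield's periodicity theorem (see \cite{BBK02}): the kernel of the differential $\Pi\otimes\Pi\to\Pi\otimes P_1\otimes\Pi$ in the standard bimodule resolution of $\Pi$ is the dual bimodule $\Pi^*$.

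\begin{lem}
\label{lem:presentation}
The graded $S$-algebra $\cD$ has a presentation with $m=\dim1_i\Pi1_i$ generators and at most $m$ relations.
\end{lem}
\begin{proof}
Let $r=\sum r_j$, and let $J\subset P$ be the ideal which it generates. Let $N$ be the quotient of $P\otimes P$ by the span of the elements $prp'\otimes p''-p\otimes p'rp''$. Define a surjection $\partial\colon N\to J$ by $\partial(p\otimes p')=prp'$. Then $N/JN=\Pi\otimes\Pi$ and $\partial(n)n'=n\partial(n')$. The last identity shows that $JN$ is a quotient of $J\otimes_PJ$, which equals $J^2$ because $P$ is hereditary. So $\partial$ is injective on $JN$, and $\ker\partial$ embeds in $\Pi\otimes\Pi$. Its image is killed by the differential above, which factors through $J/J^2$. Hence $\dim1_i(\ker\partial)1_i\le m$.

Let $\phi(p\otimes p')$ be the left side of~\eqref{eqn:D}, viewed in the polynomial ring over $S$ on the symbols $[p]$. For $p'\in1_jP1_l$, direct expansion gives
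\begin{align*}
\phi(pr_jp'\otimes p'')-\phi(p\otimes p'r_lp'')={}&\zeta_j\phi(pp'\otimes p'')-\zeta_l\phi(p\otimes p'p'')\\
&+\delta_{il}\phi(p\otimes p')[p'']-\delta_{ij}[p]\phi(p'\otimes p'').
\end{align*}
The right side is a combination of relations with coefficients of positive degree. By Nakayama's lemma, the ideal of relations is generated by the values of $\phi$ on lifts of a homogeneous basis of $1_iN1_i$. The linear term of $\phi(n)$ is $[\partial n]$. So the relations coming from a graded complement of $\ker\partial$ eliminate the variables in $1_iJ1_i$. This leaves $m$ variables and at most $m$ relations.
\end{proof}

\begin{lem}
The $S$-module $\cD$ is free of rank at most $|W\omega_i|$.
\end{lem}
\begin{proof}
For a $\cD$-algebra $C$, define a representation $U_C$ of the framed quiver as follows. At $\infty$ put $C$. At $j$ put the quotient of $C\otimes_\CC1_jP1_i$ by the $C$-span of the elements $p(r_l-\zeta_l)p'+\delta_{il}[p']p$. Let $\iota(1)=1_i$ and $\pi(p)=[p]$. This is well defined by~\eqref{eqn:D}, and it satisfies~\eqref{eqn:moment}. By induction on length, its unframed part is spanned over $C$ by lifts of a basis of $\Pi1_i$.

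Take $C=\CC$. The quotient of $U_C$ by its largest $P$-submodule killed by $\pi$ is stable, so it is a fiber of some $L_\beta$. Thus every closed point of $\Spec\cD$ comes from some $\ev_\beta$. In particular the fiber over $\zeta=0$ is finite. So the $\zeta_j$ and the relations of Lemma~\ref{lem:presentation} form a regular sequence, and $\cD$ is a finite free $S$-module.

It remains to see that the fiber over a regular $\zeta$ is reduced. Let $C=\CC[\epsilon]/\epsilon^2$ be given by a tangent vector to this fiber. The representation $\ker\epsilon/\operatorname{im}\epsilon$ obtained from $U_C$ vanishes at $\infty$. For regular $\zeta$ the unframed equations have no nonzero solution \cite{CB01}. So this representation is zero, $U_C$ is free over $C$, and its closed fiber is stable. Hence $U_C$ is a tangent vector to a fiber of $\fM_\h\to\h$, which is a reduced point. It follows that $\cD\to C$ takes values in $\CC$.
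\end{proof}

\end{document}
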